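\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\zz}{{\mathfrak z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Ergodicity in genus one and zero]{Ergodicity of Mapping Class Group Actions on Representation Varieties in Genus One and Zero}
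\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact connected Lie group and all boundary conjugacy classes, the mapping class group of a bordered surface of positive genus is ergodic on each component of the moduli space of representations. In genus zero the same is true when four boundary classes are regular. It can fail when only three are, however many non-central classes are added.
\end{abstract}
\maketitle

\section{Introduction and Results}

Consider a compact connected oriented surface $\Sigma$ of genus $p$, bounded by circles $c_0,\dots,c_n$, together with a compact connected Lie group $K$. Write $\Gamma$ for the mapping class group of $\Sigma$ relative to its boundary. Given conjugacy classes $C_0,\dots,C_n\subset K$, let $M$ be a connected component of
$$
\{\rho:\pi_1(\Sigma)\to K\ :\ \rho(c_j)\in C_j\}/K .
$$
It carries a finite $\Gamma$-invariant symplectic measure, which is in the Lebesgue class. An element of $K$ is \emph{regular} if its centralizer has dimension $\rk K$. A representation is \emph{irreducible} if its centralizer is finite modulo the center.

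\begin{thm}\label{main}
If $p\ge1$, then $\Gamma$ is ergodic on $M$.
\end{thm}

\begin{thm}\label{planar}
If $p=0$, then $\Gamma$ is ergodic on $M$ in each of the following cases.
\begin{itemize}
\item[(a)] Four of the $C_j$ are regular or, more generally, some $\rho\in M$ has regular holonomy on four boundary curves of a connected subsurface.
\item[(b)] $K$ is simple, $M$ contains an irreducible representation, and at least $4\dim K$ of the $C_j$ are non-central.
\end{itemize}
\end{thm}

Both theorems hold for every finite index subgroup of $\Gamma$. Applied to $K\times K$, they show that these actions are weakly mixing. The number four in (a) cannot be lowered, and four non-central classes do not suffice in (b).

\begin{thm}\label{examples}
Let $p=0$. In each of the following settings there are non-central classes $C_0,\dots,C_n$ such that $\dim M=2$ and $\Gamma$ acts trivially.
\begin{itemize}
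\item[(a)] $K=\SU(4)$, $n\ge3$ is arbitrary, and $C_0,C_1,C_2$ are regular.
\item[(b)] $K=\SU(6)$, $n=3$, and every $\rho\in M$ is irreducible.
\end{itemize}
\end{thm}

We do not obtain a list of all the exceptional boundary conditions in genus zero. The following criterion holds without any hypothesis.

\begin{thm}\label{criterion}
$\Gamma$ is ergodic on $M$ if and only if it has a dense orbit.
\end{thm}

Goldman conjectured ergodicity for compact $K$, and proved it when $K$ is locally a product of copies of $\SU(2)$ and $\U(1)$ \cite{G2}; see also \cite{GX}. Pickrell and Xia proved Theorem~\ref{main} for $p\ge2$ \cite{PX1,PX2}. Their results in genus one hold for almost every boundary condition (the survey \cite{CMS} quotes them without this restriction). Goldman, Lawton and Xia treated all boundary conditions for $\SU(3)$ on the one-holed torus \cite{GLX}. Theorem~\ref{main} completes the conjecture in positive genus.

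Our proof does not use these ergodicity theorems. Its main step is that the resolvent of the Laplacian of $M$ is plurisuperharmonic on Teichm\"uller space. This is a nonlinear relative of the theorem of the fixed part, and of the Hodge norm arguments of Forni \cite{Fo} and Filip \cite{Fi}. Landesman and Litt \cite{LL} applied the Hodge theory of unitary local systems to finite orbits of $\Gamma$. We also use a plumbing expansion as in \cite{Fa}, and an infinitesimal form of the transitivity of Hecke modifications.

\section{The moduli space and the Hodge star}

Let $\kk$ be the Lie algebra of $K$, let $\g=\kk\otimes\C$, and let $\kappa$ be an invariant inner product on $\kk$, extended bilinearly. We use the same letters for the flat bundles defined by $\rho$, and write $d$ for the covariant derivative. We assume $\chi(\Sigma)<0$, as otherwise $M$ is a point. Two standard facts will be needed.

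\begin{itemize}
\item[(A)] $M$ is a stratified symplectic space with connected links \cite{GHJW,SL}. Its principal stratum $M^\circ$ is an open dense real analytic symplectic manifold of finite volume. It meets every connected open subset of $M$ in a connected set.
\item[(B)] If $K$ is simply connected, the moduli space of a connected surface with prescribed boundary classes is connected. If some of these classes vary in the fundamental alcove, the values for which it is non-empty form a convex set \cite[Theorem 7.2]{AMM}.
\end{itemize}

For a flat orthogonal bundle $E$ on a compact surface $Y$, let $H(Y,E)$ be the image of $H^1(Y,\partial Y;E)$ in $H^1(Y;E)$. If $Y$ is connected of genus $q$, then
\begin{equation}\label{euler}
\dim H(Y,E)=(2q-2)\rk E+\sum_{c\subset\partial Y}\rk(\operatorname{hol}(c)-1)+2\dim H^0(Y,E).
\end{equation}
The tangent space $T_\rho M^\circ$ is the part of $H(\Sigma,\kk)$ fixed by the stabilizer of $\rho$, and the symplectic form is $\omega(v,v')=\int\kappa(v\wedge v')$. Define the Hamiltonian field $Df$ of a function by $df=\omega(Df,\cdot)$.

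Let $\rho\in M^\circ$, and let $L$ be the centralizer of a maximal torus of its stabilizer. Then $\rho$ is irreducible in $L$. So the nearby representations in $L$ with the same boundary classes form a manifold, with a slice tangent to $H(\Sigma,\mathfrak l)\supset T_\rho M^\circ$. Since $M^\circ$ is open, these representations lie in $M^\circ$, and the inclusion is an equality. Passing to a finite cover of $L$ gives:

\begin{itemize}
\item[(C)] Locally, $M^\circ$ is a product of slices at irreducible representations in a torus and in simply connected simple groups. On tangent spaces this is the splitting of $H(\Sigma,\mathfrak l)$ according to the ideals of $\mathfrak l$.
\end{itemize}

Give the interior of $Y$ the structure of a punctured Riemann surface $X$, and let $V=V_X$ be the space of square integrable holomorphic $1$-forms with values in $\g$. Then $H(Y,\g)=V\oplus\overline V$ \cite{Z}. Every closed $L^2$ form is the sum of a harmonic form and a form $dF$ in the closure of $dC_c^\infty$, and $\|\partial F\|=\|\db F\|$. On $L^2$ forms of type $(0,1)$, let $\Pi$ be the orthogonal projection to $\overline V$. Let $\B$ be the contraction that kills $\overline V$ and sends $\db F$ to $\partial F$. The closed $L^2$ forms are then exactly the forms
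\begin{equation}\label{closed}
\phi+\B\sigma+\sigma\quad(\phi\in V,\ \sigma\text{ of type }(0,1)),\qquad\text{with class }\ \phi+\Pi\sigma .
\end{equation}
If $X$ is deformed by a Beltrami differential $\nu$, it follows that $V$ is replaced by the graph of $\Pi\nu(1-\B\nu)^{-1}:V\to\overline V$. Thus $V_X$ depends holomorphically on $X$.

Harmonic forms also depend smoothly on a family of flat connections which is fixed near the punctures and has $\dim H^0$ constant. Indeed, on sections of finite Dirichlet integral, $d$ is then a smooth family of operators with closed range and kernel of constant dimension.

Let $\T$ be the Teichm\"uller space of the interior of $\Sigma$. For $X\in\T$, the Hodge star is a smooth almost complex structure $J_X$ on $M^\circ$, equal to $-i$ on $V_X$. The metric $g_X=\omega(\cdot,J_X\cdot)$ is the $L^2$ metric on harmonic forms, and its volume is the symplectic volume. These structures are $\Gamma$-equivariant and split along the product in (C).

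Call a tangent vector $v$ \emph{stationary} if $J_Xv$ does not depend on $X$. Equivalently, $v=\theta+\bar\theta$ for a class $\theta$ lying in every $V_X$. Call a smooth function $f$ stationary if $Df$ is stationary at every point.

\begin{lem}\label{curves}
If $v$ is stationary, then $v$ and $J_Xv$ restrict to zero in $H^1(\gamma,\kk)$ for every simple closed curve $\gamma$.
\end{lem}

\begin{proof}
The norm $\|v\|_X^2=\omega(v,J_Xv)$ is independent of $X$. If $v|_\gamma\neq0$, then $\int_\gamma\kappa(e,v)\ne0$ for some flat section $e$ along $\gamma$. When $X$ contains a cylinder of modulus $s$ about $\gamma$, the Cauchy--Schwarz inequality bounds $\|v\|_X^2$ below by a positive multiple of $s$. This is impossible for large $s$. The vector $J_Xv$ is also stationary.
\end{proof}

\section{Invariant functions}

\begin{prop}\label{smooth}
Let $\Gamma'\subset\Gamma$ have finite index. Every $\Gamma'$-invariant function in $L^2(M)$ is a limit of $\Gamma'$-invariant stationary functions on $M^\circ$.
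\end{prop}

All functions in this section are real. Let $\Delta_X\ge0$ be the Friedrichs extension of the Laplacian of $g_X$ on $C_c^\infty(M^\circ)$, and put $R_X=(1+\Delta_X)^{-1}$.

\begin{lem}\label{super}
For every $h\in L^2(M)$, the function $u(X)=\la h,R_Xh\ra$ is plurisuperharmonic on $\T$. If $u$ is constant, then $f=R_Xh$ and $J_XDf$ are independent of $X$.
\end{lem}

To see that this implies the proposition, let $h$ lie in the space $\mathcal H$ of $\Gamma'$-invariant functions. Then $u$ is $\Gamma'$-invariant and $0\le u\le\|h\|^2$. The quotient of $\T$ by a suitable finite index subgroup of $\Gamma'$ is a smooth connected quasi-projective variety. A bounded plurisuperharmonic function extends to a smooth compactification, so $u$ is constant. Hence $R_Xh$ is independent of $X$, and by equivariance it lies in $\mathcal H$. The self-adjoint operator $R_X$ therefore preserves $\mathcal H$, and so does every bounded function of $\Delta_X$. For $t>0$, the function
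$$
e^{-t\Delta_X}h=R_X\bigl((1+\Delta_X)e^{-t\Delta_X}h\bigr)
$$
is invariant, smooth by elliptic regularity, and stationary by the lemma. It tends to $h$ as $t\to0$.

\begin{proof}[Proof of Lemma~\ref{super}]
Let $\tau=x+iy\mapsto X_\tau$ be a holomorphic map from the unit disc to $\T$. Write $J$, $g$, $V$ for the structures on $TM^\circ$ at $\tau=0$. At each point of $M^\circ$, the space $V_{X_\tau}$ is the graph of a map $B(\tau):V\to\overline V$. Here $B$ is holomorphic, $B(0)=0$, and $\|B\|<1$ because $g_{X_\tau}$ is positive. The real operator $\mu=B\oplus\overline B$ anticommutes with $J$, and it is symmetric because $V_{X_\tau}$ is Lagrangian. Since $J_{X_\tau}=(1+\mu)J(1+\mu)^{-1}$, we have
$$
J_{X_\tau}=JA,\qquad g_{X_\tau}=g(A\,\cdot,\cdot),\qquad A=(1-\mu)(1+\mu)^{-1}.
$$
The Schwarz lemma and Cauchy's estimates give $\|\mu\|\le|\tau|$ and
$$
\mu=xS+yJS+\mu_2(\tau)+O(|\tau|^3),
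$$
where $\mu_2$ is a harmonic quadratic polynomial in $x,y$. The coefficients and the error term are bounded uniformly on $M^\circ$.

Let $W$ be the completion of $C_c^\infty(M^\circ)$ for the norm $\|f\|_W^2=\|f\|^2+\|Df\|^2$. By the bound on $\mu$, it is the form domain of every $\Delta_{X_\tau}$. Let $D^*$ be the adjoint of $D:W\to L^2(TM^\circ)$. Then $f_\tau=R_{X_\tau}h$ satisfies
$$
f_\tau=\bigl(1+D^*(A-1)D\bigr)^{-1}f_0,\qquad u(X_\tau)=\la f_0,f_\tau\ra_W .
$$
In particular $u$ is smooth. Put $v=Df_0$. Since $A=1-2\mu+2\mu^2+O(|\tau|^3)$,
$$
u(X_\tau)=u(X_0)+2\la\mu v,v\ra-2\|\mu v\|^2+4\|D^*\mu v\|_W^2+O(|\tau|^3).
$$
With $w=Sv$, $\varphi=D^*w$ and $\psi=D^*Jw$, we obtain at $\tau=0$
$$
(\partial_x^2+\partial_y^2)u=-8\bigl(\|w\|^2-\|\varphi\|_W^2-\|\psi\|_W^2\bigr).
$$
Now $\la w,D\varphi\ra=\|\varphi\|_W^2$ and $\la w,JD\psi\ra=-\|\psi\|_W^2$. Also $\la D\varphi,JD\psi\ra=0$. Indeed, up to sign this is the integral of the Poisson bracket $\{\varphi,\psi\}$, which vanishes for functions in $C_c^\infty$ and hence on $W$. Therefore
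$$
\|w\|^2-\|\varphi\|_W^2-\|\psi\|_W^2=\|w-D\varphi+JD\psi\|^2+\|\varphi\|^2+\|\psi\|^2\ge0,
$$
and $u$ is plurisuperharmonic.

If $u$ is constant, then $\varphi=\psi=0$, and hence $w=0$. So the first derivatives of $A$ at $\tau=0$ kill $v$. It follows that $f_\tau$ and $J_{X_\tau}Df_\tau$ have zero derivative there. As the disc was arbitrary, both are independent of $X$.
\end{proof}

A dense orbit lies in $M^\circ$, and forces every continuous invariant function on $M^\circ$ to be constant. Conversely, almost every orbit of an ergodic action on $M$ is dense. This proves Theorem~\ref{criterion}.

\section{Ergodicity}

What remains is a local statement.

\begin{prop}\label{local}
Suppose that $p\ge1$, or that $p=0$ and hypothesis {\rm(a)} of Theorem~\ref{planar} holds. Then every stationary function $f$ on an open subset of $M^\circ$ is locally constant.
\end{prop}

It is enough to show that $Df=0$ on a dense set. By analyticity, a curve whose holonomy is regular at one point of $M$ has regular holonomy on a dense open subset of $M^\circ$. Regularity passes to the factors in (C), so these factors may be treated separately. For the torus, Lemma~\ref{curves} gives $Df=0$. It does so also for $\SU(2)$ in genus zero, where traces of simple closed curves separate the points of $M$ \cite{GX}, so that their differentials span on a dense set.

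We may therefore assume that $K$ is simply connected and simple of rank $r$, that the points of $M^\circ$ are irreducible, that $\dim M>0$, and that $r\ge2$ if $p=0$. In particular $T_\rho M^\circ=H(\Sigma,\kk)$. The next lemma needs only some of these assumptions.

\begin{lem}\label{generic}
Let $K$ be simple and let the points of $M^\circ$ be irreducible. Fix a connected subsurface $Y$ of genus $q$ and a separating simple closed curve $\delta$. On a dense open subset of $M^\circ$ the following hold.
\begin{itemize}
\item[(i)] Suppose $H^0(Y,\kk)\ne0$. If $Y$ has $a$ boundary curves with regular holonomy and $b$ others with non-central holonomy, then $am+2b\le(2-2q)m$ for some $m$ with $0<m<\dim K$.
\item[(ii)] If $H^0(\,\cdot\,,\kk)$ is abelian on both sides of $\delta$, then $\rho(\delta)$ is regular.
\end{itemize}
\end{lem}

\begin{proof}
Work where the dimensions of $H^0(Y,\kk)$ and $\zz=H^0(\delta,\kk)$ are locally constant. Then each $e\in H^0(Y,\kk)$ persists under deformation, so $[e,v|_Y]=0$ in $H^1(Y,\kk)$ for all $v\in T_\rho M^\circ$. The same holds on $\delta$.

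(i) Take $e\ne0$. On the flat summand $\mm=[e,\kk]$, of rank $m$, the operator $\ad e$ is invertible. Classes in $H(Y,\mm)$ extend by zero to $\Sigma$, so $H(Y,\mm)=0$. Now apply \eqref{euler} to $\mm$. A regular holonomy contributes $m$ to the sum, since its fixed space is a Cartan subalgebra containing $e$. A non-central holonomy acts non-trivially on $\mm$, since $\mm$ generates $\kk$. It contributes at least $2$, since it commutes with the invertible skew operator $\ad e$.

(ii) Let $\mathfrak s',\mathfrak s''\subset\zz$ be the two abelian algebras. Restriction $T_\rho M^\circ\to H^1(\delta,\kk)\cong\zz$ is adjoint to the Mayer--Vietoris map $\zz\to H(\Sigma,\kk)$, whose kernel is $\mathfrak s'+\mathfrak s''$. So its image is $(\mathfrak s'+\mathfrak s'')^\perp$, and we have seen that this image is central in $\zz$. Projecting, we find that $[\zz,\zz]$ is a sum of two abelian subalgebras. The dimension of a compact semisimple algebra is at least three times its rank, so $[\zz,\zz]=0$.
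\end{proof}

We now choose a curve $\gamma$, and let $Z$ be $\Sigma$ cut along $\gamma$. We claim that on a dense open set $\rho(\gamma)$ is regular and $H^0(Z,\kk)=0$.

Let $p\ge1$, and let $x_i,y_i,c_j$ be standard generators of $\pi_1(\Sigma)$. Take for $\gamma$ the non-separating curve $x_1$. Let $T$ be a maximal torus and $w$ a Coxeter element. A lift of $w$ is regular, because it fixes no vector tangent to $T$ and permutes the root spaces in $r$ cycles. Since $t\mapsto w(t)t^{-1}$ maps $T$ onto itself, there is a representation that sends $x_1$ to this lift and the other generators into $T$. It lies in $M$ by (B), so $\rho(\gamma)$ is generically regular. If $H^0(Z,\kk)\ne0$, then (i) forces $p=1$ and all $C_j$ central. But then $\dim M=0$ by \eqref{euler}.

Let $p=0$. Keep three of the four regular curves, and enclose all other boundary curves of the subsurface in a single curve. That curve has a regular curve on each side, so it is generically regular by (ii). We obtain a four-holed sphere with regular boundary. Let $\gamma$ cut it into pairs of pants $Q^+$ and $Q^-$. Then $\rho(\gamma)$ is regular by (ii), and $H^0(Q^\pm,\kk)=0$ by (i). This proves the claim.

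Write $\rho(\gamma)=\exp(2\pi i\xi)$ up to conjugacy, with $\xi$ in the open alcove. Where $H^0(Z,\kk)=0$, the restriction to $H^1(\gamma,\kk)$ is onto by the duality used in (ii), so $\rho\mapsto\xi$ is a submersion.

Consider the affine functions $\beta=\alpha+m$, where $\alpha$ is a root or zero and $m\in\Z$. Put $\g_\beta=\g_\alpha$, where $\g_0$ is the Cartan subalgebra, and write $\beta>0$ if $\beta(\xi)>0$. Each $\beta>0$ is uniquely a sum of simple affine roots $\alpha_0,\dots,\alpha_r$, and its \emph{height} is the number of summands. Call $\xi$ \emph{generic} if $\alpha_0(\xi),\dots,\alpha_r(\xi)$ are linearly independent over $\mathbb Q$.

Let $\hat Z$ be the interior of $Z$, made into a punctured Riemann surface. Its two new ends are half-cylinders $\{\Re\zeta\le0\}$ and $\{\Re\zeta'\ge0\}$, with $\zeta,\zeta'\in\C/2\pi i\Z$. We call them the $+$ end and the $-$ end. In flat frames, a form $\phi\in V_{\hat Z}$ has on these ends the expansions
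$$
\sum_{\beta>0}\phi^+_\beta e^{\beta(\xi)\zeta}d\zeta,\qquad
\sum_{\beta>0}\phi^-_\beta e^{-\beta(\xi)\zeta'}d\zeta',\qquad \phi_\beta^\pm\in\g_{\pm\beta}.
$$
Abbreviate $\phi^\pm_{\alpha_i}$ to $\phi_i^\pm$. Fix a cutoff function $\chi$, supported in the two ends and depending only on $\Re\zeta$ and $\Re\zeta'$, which equals $1$ for $\Re\zeta\le-1$ and for $\Re\zeta'\ge1$.

Suppose $H^0(Z,\kk)=0$. By a \emph{slice} through $\rho$ we now mean a small family of flat connections $\nabla_x$ on $\hat Z$, for $x$ in an open set $U\subset\R^k$, with two properties. It is independent of $x$ on all ends, and $u\mapsto[\partial_u\nabla_x]$ is an isomorphism $\R^k\to H(Z,\kk)$. Gluing maps $U$ to $M^\circ$, and $\xi$ is constant on $U$.

\begin{lem}\label{sew}
Let $v=\theta+\bar\theta$ be stationary and let $\xi$ be generic. Then $\theta|_Z$ is represented by a form $\vartheta\in V_{\hat Z}$, and
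$$
\kappa(\vartheta_i^+,\phi_i^-)+\kappa(\vartheta_i^-,\phi_i^+)=0\qquad\text{for all }\phi\in V_{\hat Z}\text{ and }0\le i\le r.
$$
\end{lem}

\begin{lem}\label{hecke}
Let $f$ be a smooth function on a slice $U$, with Hamiltonian field $\vartheta+\bar\vartheta$, where $\vartheta\in V_{\hat Z}$. If all the $\vartheta_i^\pm$ vanish throughout $U$, then $\vartheta=0$.
\end{lem}

\begin{lem}\label{together}
For a dense set of $\rho\in M^\circ$, the point $\xi$ is generic and one can choose $\hat Z$ and a slice through $\rho$ with the following property. At each point of the slice and for each $i$, the functionals $\phi\mapsto\phi_i^+$ and $\phi\mapsto\phi_i^-$ on $V_{\hat Z}$ are both zero or both non-zero.
\end{lem}

These lemmas imply Proposition~\ref{local}. Take a slice as in Lemma~\ref{together}, and apply Lemma~\ref{sew} to $v=Df$ at each of its points. The restriction of $f$ to the slice has Hamiltonian field $v|_Z=\vartheta+\bar\vartheta$. Taking $\phi=\vartheta$ gives $\kappa(\vartheta_i^+,\vartheta_i^-)=0$, and $\kappa$ pairs the lines $\g_{\alpha_i}$ and $\g_{-\alpha_i}$ perfectly. So if $\vartheta_i^+\ne0$, then $\vartheta_i^-=0$, and then $\phi_i^-=0$ for all $\phi$. This contradicts Lemma~\ref{together}. Hence $\vartheta_i^+=0$, and likewise $\vartheta_i^-=0$.

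By Lemma~\ref{hecke}, $\theta|_Z=0$. Thus $v$ and $J_Xv$ can be represented by forms supported in disjoint annuli parallel to $\gamma$, and $\|v\|_X^2=\omega(v,J_Xv)=0$.

\begin{proof}[Proof of Lemma~\ref{sew}]
For large real $s$, let $X_s\in\T$ be obtained from $\hat Z$ by truncating the two ends at length $s$ and identifying $\zeta'=\zeta+s$. The class $\theta$ has a holomorphic representative $\theta_s$ on $X_s$. By Lemma~\ref{curves}, its expansion on the neck has no term with $\beta=0$:
$$
\theta_s=\sum_{\beta>0}\bigl(\theta_\beta^+e^{\beta(\xi)\zeta}+\theta_\beta^-e^{-\beta(\xi)\zeta'}\bigr)d\zeta .
$$
The coefficients depend on $s$. On each end of $\hat Z$, the terms that grow towards the puncture add up to $d\Theta$, where
$$
\Theta=-\sum_{\beta>0}\frac{e^{-\beta(\xi)s}}{\beta(\xi)}\,\theta_\beta^-e^{-\beta(\xi)\zeta}
\quad\text{and}\quad
\Theta=\sum_{\beta>0}\frac{e^{-\beta(\xi)s}}{\beta(\xi)}\,\theta_\beta^+e^{\beta(\xi)\zeta'}
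$$
on the $+$ and $-$ ends respectively. So $\theta_s-d(\chi\Theta)$ extends to a closed $L^2$ form $\psi+\sigma$ on $\hat Z$, with class $\theta|_Z$. Here $\psi$ has type $(1,0)$ and $\sigma=-\Theta\,\db\chi$.

For any $L^2$ form $\psi$ of type $(1,0)$, define $\psi_\beta^\pm$ by orthogonal projection to the corresponding mode on $\{\Re\zeta\le-1\}$ or $\{\Re\zeta'\ge1\}$. Define $N_\beta\psi$ to be
$$
\beta(\xi)^{-1}\psi_\beta^-e^{-\beta(\xi)\zeta}\,\db\chi\ \text{ on the $+$ end},\qquad
-\beta(\xi)^{-1}\psi_\beta^+e^{\beta(\xi)\zeta'}\,\db\chi\ \text{ on the $-$ end},
$$
and zero elsewhere. Then $\|N_\beta\|=O(e^{2\beta(\xi)})$. Put $N(s)=\sum_{\beta>0}e^{-\beta(\xi)s}N_\beta$. For our form $\psi$ we have $\psi_\beta^\pm=\theta_\beta^\pm$, and therefore $\sigma=N(s)\psi$.

By \eqref{closed}, $\psi=\vartheta+\B\sigma$ with $\vartheta\in V_{\hat Z}$, and $\theta|_Z=\vartheta+\Pi\sigma$. Hence $\vartheta$ and $\Pi\sigma$ are independent of $s$. On the other hand, for large $s$,
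$$
\Pi\sigma=\sum_{l\ge0}\Pi N(s)\bigl(\B N(s)\bigr)^l\vartheta .
$$
This expands to an absolutely convergent series of exponentials $e^{-\lambda s}$, where $\lambda>0$ runs over sums of the numbers $\alpha_i(\xi)$. As its sum is constant, all its coefficients vanish. In particular $\theta|_Z=\vartheta$.

Since $\xi$ is generic, the coefficient for $\lambda=\alpha_i(\xi)$ is $\Pi N_{\alpha_i}\vartheta$. So $\int\kappa(\phi\wedge N_{\alpha_i}\vartheta)=0$ for all $\phi\in V_{\hat Z}$. The integrals of $d\zeta\wedge d\chi$ and $d\zeta'\wedge d\chi$ over the two ends are non-zero and opposite. This gives the stated identity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hecke}]
For $u\in\C^k$ put $a_u=\partial_u\nabla_x$, a closed form of compact support. Then $df=\eta+\bar\eta$, where $\eta(u)=\int\kappa(\vartheta\wedge a_u)$. The derivative $\vartheta_u=\partial_u\vartheta$ is an $L^2$ form of type $(1,0)$, with $d\vartheta_u=-[a_u\wedge\vartheta]$. Moreover
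$$
d\eta(u,u')=\int\kappa(\vartheta_u\wedge a_{u'})-\int\kappa(\vartheta_{u'}\wedge a_u).
$$

Suppose that at some point of $U$ we have $a_u^{0,1}=\db F$ and $a_{u'}^{0,1}=\db F'$, with $F$ and $F'$ bounded except perhaps on the $+$ end. These sections are holomorphic on the ends. By Stokes' theorem on a truncation of $\hat Z$,
$$
\int\kappa(\vartheta_u\wedge a_{u'})=-\oint\kappa(F',\vartheta_u)-\int\kappa([F',dF]\wedge\vartheta).
$$
Only the $+$ end contributes to the contour integral, since $\vartheta_u$ and $\vartheta$ decay on all ends. Antisymmetrizing, and using $[F',dF]-[F,dF']=d[F',F]$, we get
\begin{equation}\label{residue}
d\eta(u,u')=\oint\Bigl(\kappa(F,\vartheta_{u'})-\kappa(F',\vartheta_u)+\kappa([F,F'],\vartheta)\Bigr).
\end{equation}

If $[a_u],[a_{u'}]\in V$, then by \eqref{closed} we can take $F,F'$ of finite Dirichlet integral, hence bounded. In that case $d\eta(u,u')=0$. Since $d\eta=-d\bar\eta$, complex conjugation shows that $d\eta(u,u')=0$ also when $[a_u],[a_{u'}]\in\overline V$.

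Now let $l\ge2$, and assume that $\vartheta_\beta^+=0$ throughout $U$ for all $\beta$ of height less than $l$. The same coefficients of every $\vartheta_u$ then vanish. Take $\beta,\beta'>0$ with heights adding up to $l$, and take $E\in\g_{-\beta}$ and $E'\in\g_{-\beta'}$. On the $+$ end put $A=Ee^{-\beta(\xi)\zeta}$, and choose $u$ with $[a_u]=\Pi\db(\chi A)\in\overline V$. By \eqref{closed}, $a_u^{0,1}=\db F$ with $F-\chi A$ bounded. Choose $u'$ and $F'$ in the same way from $E'$.

The left side of \eqref{residue} is zero. By the inductive hypothesis, the only surviving term on the right is a non-zero multiple of $\kappa([E,E'],\vartheta^+_{\beta+\beta'})$. The negative part of the loop algebra of $\g$ is generated by its $r+1$ simple root spaces \cite[Chapter 7]{Kac}, so the brackets $[E,E']$ span its part of height $-l$. Hence the coefficients of height $l$ vanish too.

By induction $\vartheta$ vanishes on the $+$ end, and similarly on the $-$ end. Every component of $\hat Z$ contains one of these ends, so $\vartheta=0$.
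\end{proof}

\begin{proof}[Proof of Lemma~\ref{together}]
Let $p\ge1$, and let $M'\subset M^\circ$ be the set where $\rho(\gamma)$ is regular. Apply (B) to $Z$. It shows that the map from $M$ to the alcove has convex image, and has connected fibers over the open alcove. The preimage of the open alcove is thus connected, and by (A) so is $M'$.

Let $\T_Z$ be the Teichm\"uller space of $\hat Z$. Extend the flat bundles over the punctures by the $L^2$ condition. Over $M'\times\T_Z$, the space $V_{\hat Z}$ and the kernel of $\phi\mapsto\phi_i^\pm$ then become the spaces of sections of real analytic families of holomorphic bundles on compact Riemann surfaces. By semicontinuity, their dimensions are minimal on a dense open set. Let $I^\pm$ be the set of $i$ for which $\phi\mapsto\phi_i^\pm$ is zero on that set. Since $\rho\mapsto\xi$ is open on a dense open set, it suffices to show that $I^+=I^-$.

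Multiplying $\rho(x_1)$ by a central element preserves $M'$ and does not change the flat bundle $\g$. It relabels the coefficients $\phi_i^\pm$ through the usual action of the center of $K$ on the extended Dynkin diagram. So $I^+$ is invariant under this action.

There is also a mapping class that reverses $\gamma$ and exchanges its two sides. It shows that $I^-$ is the image of $I^+$ under the opposition involution $-w_0$ of the diagram. This involution is trivial except in types $A_r$, $D_{2l+1}$ and $E_6$. In those types the center is transitive on the nodes, on the four end nodes, and on the three legs, respectively. So $-w_0$ preserves each orbit of the center, and $I^-=I^+$.

Let $p=0$, so that $r\ge2$. We first move $\rho$ to make $\xi$ generic, and then show that all the functionals can be made non-zero. This condition persists on a small slice.

Begin with $Q^+$ in place of $Z$. By the Mehta--Seshadri correspondence in the form of \cite{TW}, its irreducible representations with given regular boundary classes correspond to an open set of $K^\C$-bundles on $\mathbb P^1$ with Borel subalgebras at three points. The space $V$ becomes the space of adjoint-valued forms with simple poles and residues in the three nilradicals. The mode $\alpha+m$ becomes $\g_\alpha z^m\,dz/z$.

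After a small deformation of $\rho$ inside $Q^+$, the bundle is a general one. It is then trivial, with the standard Borel subalgebra $\bb$ at the $+$ end $z=0$, the opposite one $\bb_-$ at $\infty$, and a general one $\bb'$ at $1$. So $V$ consists of the forms
$$
\Bigl(\frac{e_+}{z}-\frac{e}{z-1}\Bigr)dz=\bigl(e_++ze+O(z^2)\bigr)\frac{dz}{z},\qquad e\in(\bb'+\g_0)^\perp ,
$$
where $e_+$ is the part of $e$ in the positive root spaces. Up to a non-zero factor, $\phi_i^+$ is the component of $e$ in the root space $\g_{\alpha_i}$.

It is therefore enough that $(\g_0+\g_\alpha)\cap\bb'=0$ for each root $\alpha$. This is a Zariski open condition on $\bb'$, and by the Weyl group we may assume that $\alpha$ is simple. Test it on $\bb'=e^{\ad E}\bb_-$, where $E$ is a sum of non-zero vectors, one from each simple root space of $\g$. An element of $\bb\cap\bb'$ has the form $e^{\ad E}h$ with $h\in\g_0$. If it lies in $\g_0+\g_\alpha$, then $[E,h]\in\g_\alpha$ and $[E,[E,h]]=0$. Since $r\ge2$, $\ad E$ is injective on $\g_\alpha$. Thus $[E,h]=0$ and $h=0$.

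To pass from $Q^+$ to $Z$, take $\phi$ on $Q^+$ with $\phi_i^+\ne0$. On the other two ends of $Q^+$ it has a decaying primitive. Cut off this primitive far out, and choose $\hat Z$ to contain a correspondingly large part of the punctured surface $Q^+$. Extension by zero gives a closed form on $\hat Z$ whose $(0,1)$-part $\sigma$ is as small as we wish. By \eqref{closed}, it lies within $2\|\sigma\|$ of an element of $V_{\hat Z}$. The $i$-th coefficient of that element is non-zero once $\sigma$ is small. The other component of $Z$ is treated in the same way, using $Q^-$.
\end{proof}

Since $M^\circ$ is connected, Propositions~\ref{smooth} and~\ref{local} give Theorem~\ref{main} and Theorem~\ref{planar}(a), for every finite index subgroup of $\Gamma$.

In case (b), choose a four-holed sphere in $\Sigma$ each of whose boundary curves cuts off at least $\dim K$ non-central classes. By Lemma~\ref{generic}(i), generically $H^0=0$ on both sides of each of these curves. By (ii) their holonomies are regular. So (b) implies (a), and Theorem~\ref{planar} is proved.

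\section{Trivial actions in genus zero}

\begin{proof}[Proof of Theorem~\ref{examples}{\rm(a)}]
Fix $t$ with $0<3nt<\pi$, and put
$$
z(t)=\diag(e^{3it},e^{-it},e^{-it},e^{-it}).
$$
Choose an irreducible triple of regular elements of $\SU(3)$ very close to the identity, with $u_0u_1u_2=1$. Put $u_j=1$ for $j\ge3$. Let $C_0$ be the class of $z(-nt)\diag(1,u_0)$, and for $j\ge1$ let $C_j$ be the class of $z(t)\diag(1,u_j)$. These classes are non-central, and the first three are regular.

For $j\ge1$, an element of $C_j$ moves each point of the unit sphere in $\C^4$ by an angle of at most $3t$. Equality holds only on its $e^{3it}$-eigenline. Given $\rho\in M$, let $x$ be a unit eigenvector of $\rho(c_0)$ with eigenvalue $e^{-3int}$. Then $\rho(c_1\cdots c_n)$ moves $x$ by $3nt$. By the triangle inequality, $x$ lies on the $e^{3it}$-eigenline of every $\rho(c_j)$ with $j\ge1$.

On $x^\perp$, the holonomies $\rho(c_j)$ with $j\ge3$ are scalars. Hence $M$ is the $\SU(3)$ moduli space of the pair of pants obtained by capping $c_3,\dots,c_n$, and it has dimension $3\cdot6-2\cdot8=2$. The group $\Gamma$ acts through the mapping class group of that pair of pants, and so acts trivially.
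\end{proof}

The second example was suggested by applying Katz's middle convolution \cite{Katz} to the same pair of pants. We construct it directly, using the factorization of \cite{BW}.

\begin{proof}[Proof of Theorem~\ref{examples}{\rm(b)}]
We work in $\U(6)$; multiplying the classes by suitable scalars moves the example to $\SU(6)$. Let $P$ be an orthogonal projection of rank $3$. Put $g=\lambda P+\mu(1-P)$, where $1,\lambda,\mu$ are distinct numbers of modulus one. Then $A=(1-g)^{-1}$ satisfies $A+A^*=1$, and so does its compression $A_E$ to any subspace $E$. Hence the operator $g_E$ that equals $1-A_E^{-1}$ on $E$ and $1$ on $E^\perp$ is unitary. If $E\subset E'$, then $g_E$ and $g_{E'}$ agree on $A_{E'}E\oplus(E')^\perp$.

Let $e_1,e_2,e_3,f_1,f_2,f_3$ be an orthonormal basis, and put $E_j=\la e_j,f_j\ra$. Define $g_1,g_2,g_3$ by
$$
g_1=g_{E_1},\qquad g_1g_2=g_{E_1+E_2},\qquad g_1g_2g_3=g .
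$$
Each $g_j-1$ has rank at most $2$. Take $P$ to project onto the span of the vectors $e_j+\epsilon\sum_{l\ne j}f_l$, with $\epsilon>0$ small. An operator that commutes with all $g_j$ commutes with $P$ and preserves each $E_j$. The compression of $P$ to $E_j$ is $\diag(1,0)+O(\epsilon^2)$, so this operator is diagonal in a basis within $O(\epsilon^2)$ of the given one. In that basis, $P$ has non-zero entries joining $e_j$ to $f_l$ for all $j\ne l$. The operator is therefore scalar, and the triple is irreducible.

By irreducibility, the eigenvalues can be perturbed freely, subject to the determinant relation. So we may assume that $g_j$ has eigenvalues $1,1,1,1,x_j,y_j$, and that every multiplicative relation among $\lambda,\mu,x_j,y_j$ is a power of $\lambda^3\mu^3=\prod x_jy_j$. Let $C_0,\dots,C_3$ be the classes of $g^{-1},g_1,g_2,g_3$. Taking determinants on an invariant subspace shows that every $\rho\in M$ is irreducible. Each class has dimension $18$, so $\dim M=4\cdot18-2\cdot35=2$.

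Let $\gamma$ be a simple closed curve with two boundary circles on each side, and let $\rho\in M$. After relabeling, $\rho(\gamma)=g_1g_2=gg_3^{-1}$, where $g,g_j$ now denote elements of the above classes. This operator fixes a plane pointwise. The fixed space of $g_3$ meets both eigenspaces of $g$, which gives two common eigenvectors of $g$ and $g_3$.

On the orthogonal complement of these two vectors, $g$, $g_3$ and $\rho(\gamma)$ have eigenvalue multiplicities $(2,2)$, $(2,1,1)$ and $(2,1,1)$, or coarser ones. Their classes have total dimension at most $28<2\dim\SU(4)$. By \eqref{euler}, this complement splits into two invariant summands. The two remaining eigenvalues of $\rho(\gamma)$ cannot both lie in one summand, since determinants on the other would give a forbidden relation. So determinants leave only finitely many possibilities for each of them.

The class of $\rho(\gamma)$ is therefore constant on $M$. The Dehn twist about $\gamma$ is the time-one map of the twist flow generated by $\log\rho(\gamma)$, whose Hamiltonian is a class function of $\rho(\gamma)$ \cite{G1}. This Hamiltonian is constant, so the twist acts trivially. Boundary twists also act trivially, and Dehn twists generate $\Gamma$.
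\end{proof}

\end{document}
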